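\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\OC}{\mathcal{O}\mathbb{C}}
\newcommand{\OB}{\mathcal{O}\mathbb{B}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\ket}{\mathrm{k\acute{e}t}}
\newcommand{\inthom}{R\mathscr{H}\mathrm{om}}
\DeclareMathOperator{\dR}{dR}
\DeclareMathOperator{\RH}{RH}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\IC}{IC}
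\DeclareMathOperator*{\colim}{colim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{$p$-adic Hodge theory with Zariski-constructible coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Rigid analytic spaces, perverse sheaves, filtered $\sD$-modules, de Rham representations}
\subjclass{14G22, 14F30, 14F10}

\begin{abstract}
We attach a filtered holonomic $\sD$-module to every perverse $\Q_p$-sheaf on a smooth rigid space over a $p$-adic field. The filtration has the strictness and Cohen--Macaulay properties of Saito's Hodge filtration, with no projectivity hypothesis. We use this functor to define de Rham complexes of sheaves, and prove that they are stable under the six operations. In particular, intersection cohomology with coefficients in a de Rham local system is de Rham, as conjectured by Bhatt and Hansen.
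\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This paper extends $p$-adic Hodge theory from local systems to Zariski-constructible sheaves. Fix a $p$-adic field $K$. For a rigid space $X/K$, let $D^b_{zc}(X)$ be the category of Zariski-constructible $\Q_p$-complexes of Bhatt--Hansen \cite{BH}. Following Fontaine \cite{Fon}, we call a complex \emph{almost de Rham} if the stalks of its cohomology sheaves at classical points have integer Sen weights. Our first result produces from any perverse sheaf a filtered $\sD$-module that behaves like the one underlying a mixed Hodge module.

\begin{theorem}[The Riemann--Hilbert functor]\label{A}
For each smooth rigid space $X/K$ of dimension $d$, there is an exact functor $\RH$ from $D^b_{zc}(X)$ to the bounded derived category of filtered coherent right $\sD_X$-modules. It carries a natural automorphism $\sigma$, and has the following properties.
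\begin{enumerate}
\item \emph{Local systems:} $\RH(L[d])=\omega_X\otimes E(L)$ for a filtered vector bundle $E(L)$ with integrable connection, and $E(L)^{\sigma=1}=D_{\dR}(L)$ (Proposition~\ref{snc}).
\item \emph{Perverse sheaves:} If $P$ is perverse, then $\RH(P)$ is a single holonomic module with a good filtration, and $\gr\RH(P)$ is Cohen--Macaulay. The functor is exact on perverse sheaves and sends all morphisms between them to strict morphisms (Theorem~\ref{perverse}).
\item \emph{Proper pushforward:} $\RH\circ Rf_*\simeq f_+\circ\RH$ for every proper $f$, and $f_+\RH(P)$ is strict (Proposition~\ref{RHpush}, Theorem~\ref{perverse}).
\item \emph{Duality:} $\RH$ takes Verdier duality to duality of filtered $\sD$-modules (Theorem~\ref{duality}).
\item \emph{The other operations:} After forgetting filtrations, $\RH$ commutes with $f^*$, $f^!$ and local cohomology. On almost de Rham complexes it also commutes with $\otimes$ and $\inthom$ (Proposition~\ref{local}, Theorem~\ref{operations}).
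\item \emph{Faithfulness:} $\RH$ is faithful on almost de Rham perverse sheaves. If $X$ is proper and $F,G$ are almost de Rham, then $\Ext^i_{\sD_X}(\RH F,\RH G)\simeq D_{\mathrm{pdR}}(\Ext^i(F_C,G_C))$, and the two $\Ext$ groups have the same dimension (Theorem~\ref{perverse}, Corollary~\ref{ext}).
\end{enumerate}
\end{theorem}

In Saito's theory \cite{Saito}, the Hodge filtration is extra data, and strictness of direct images needs a projectivity or K\"ahler hypothesis. Here the filtration comes from the Galois action, and properness is enough. Thus (3) applies to the Hopf fibration of \cite[\S4.5]{BH}, for which the decomposition theorem fails.

The automorphism $\sigma$ tells us which complexes should be called de Rham.

\begin{definition}[De Rham sheaves, \S\ref{sec:dR}]\label{introdef}
A complex $F$ on a smooth rigid space is \emph{de Rham} if it is almost de Rham and $\sigma$ is the identity of $\RH(F)$ in the derived category of unfiltered $\sD$-modules. If $X$ is \emph{embeddable}, i.e., admits a closed immersion $i$ into a smooth space, then $F\in D^b_{zc}(X)$ is de Rham if $i_*F$ is. A perverse sheaf on an arbitrary rigid space is de Rham if it is so on affinoid opens.
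\end{definition}

\begin{theorem}[The six operations on de Rham sheaves, Theorems~\ref{smoothdR}, \ref{embedded} and \ref{singular}]\label{B}
In (1)--(3), all spaces are embeddable; in (4) they are arbitrary.
\begin{enumerate}
\item \emph{Stalks:} A sheaf is de Rham if and only if its stalks at classical points are de Rham representations.
\item \emph{Operations:} De Rham complexes are preserved by $f^*$, $f^!$, $\otimes$, $\inthom$, Verdier duality, $Rf_*$ for proper $f$, and $j_!j^*$ and $Rj_*j^*$ for Zariski-open immersions $j$.
\item \emph{Cohomology objects:} The ordinary and perverse cohomology sheaves of a de Rham complex are de Rham.
\item \emph{Perverse sheaves:} De Rham perverse sheaves are preserved by subquotients, duality, and perverse direct images along proper maps. They include the intermediate extensions of all de Rham local systems.
\end{enumerate}
\end{theorem}

By passing to projective compactifications, one gets all six operations on quasi-projective varieties over $K$. For example, if $f$ is any morphism of such varieties and $F$ is a constructible sheaf with de Rham stalks, then $R^if_*F$ and $R^if_!F$ have de Rham stalks. On the rigid side we obtain all of \cite[Conjecture 4.16]{BH}.

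\begin{corollary}[Intersection cohomology, Theorem~\ref{IH}]\label{C}
Let $X$ be Zariski-open in a proper rigid space $\overline X/K$. Let $L$ be a de Rham $\Z_p$-local system on a smooth Zariski-open subset of $\overline X$. Then $H^i(X_C,\IC(L))$ and $H^i_c(X_C,\IC(L))$ are de Rham representations of $G_K$ for all $i$.
\end{corollary}

\begin{remark}[Earlier work]
For local systems, the theory is due to Scholze \cite{Sch} and Liu--Zhu \cite{LZ}. Diao--Lan--Liu--Zhu \cite{DLLZ} and Lan--Liu--Zhu \cite{LLZ} treat a normal crossings boundary, and we build on their work.

Bhatt and Lurie have announced a functor to filtered coherent $\sD$-modules for ``weakly Hodge--Tate'' sheaves on smooth proper varieties, compatible with proper pushforward and duality and well behaved for the perverse $t$-structure \cite[\S5]{ICM}. In that setting, credit for these statements belongs to them. So does the plan of tensoring constructible sheaves with period sheaves and bounding the result by perfectoidization. We know of no written proof of their theorem and do not use it. As far as we know, holonomicity, Theorem~\ref{A}~(5) and (6), and Theorem~\ref{B} are new even for varieties.

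Yang \cite{Yang} recently proved Corollary~\ref{C} for proper $X$ and constant coefficients, using his decomposition theorem. For general $L$ and proper $X$, he obtains the degrees $|i|\ge b$, where $b$ is the dimension of the boundary, and some further special cases. Wiersig \cite{Wie} has proposed another definition of de Rham complexes, through a solution functor; we do not compare the two.
\end{remark}

We briefly describe the proofs. Tensoring a complex $F$ with Fontaine's $B_{\dR}[\log t]$ gives a filtered module $\dR(F)$ over $\Omega^\bullet_X$, and $\RH(F)$ is the corresponding $\sD$-module. Compatibilities between exact functors can be checked on local systems with a normal crossings boundary. Strictness cannot, because it is not preserved by cones. We deduce it from three facts about the complex $\gr\RH(P)$ on $T^*X$: it lies in degrees $\le0$, so does its dual, and its support is isotropic. Together they force it to be a Cohen--Macaulay sheaf. The de Rham condition is not preserved by cones either. But it says that one automorphism is the identity, and every functor preserves such a condition. This is why Theorem~\ref{B} follows from the compatibilities in Theorem~\ref{A}.

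\subsection*{Conventions}
The field $K$ is complete and discretely valued of characteristic $0$, with perfect residue field of characteristic $p$. We write $C$ for a completed algebraic closure, $G_K$ for the Galois group, and $\chi$ for the cyclotomic character. Rigid spaces are quasi-compact and separated, unless they are introduced as open subsets. We treat the components of a smooth space separately when naming its dimension. Its canonical bundle is $\omega_X$.

We put $D^b_{zc}(X)=D^b_{zc}(X,\Z_p)[1/p]$, with the operations and $t$-structures of \cite[Theorems 3.36, 3.40, 4.11]{BH}. A \emph{sheaf} is an object in the heart of the standard $t$-structure, and local systems always have $\Z_p$-lattices. We write $\omega_X^{\et}$ for the dualizing complex and $\bD$ for Verdier duality, and set $f^!=\bD f^*\bD$. For proper $f:Y\to X$ there is a trace $Rf_*\omega^{\et}_Y\to\omega^{\et}_X$ inducing $Rf_*\bD\simeq\bD Rf_*$. It is compatible with composition, and is the adjunction map for closed immersions \cite[\S7]{LRZ}.

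Filtrations are decreasing, and $\Fil^a(M(k))=\Fil^{a+k}M$. Filtered derived categories are the derived $\infty$-categories of Rees modules. A filtered complex is \emph{strict} if all maps $\mathcal H^i(\Fil^k)\to\mathcal H^i$ are injective.

\section{The filtered de Rham complex of a sheaf}

In this section, we construct $\dR(F)$ and compute it on a class of generators.

\subsection{Construction}
Let $X$ be a rigid space, and let $\nu$ be the projection from its pro-\'etale site \cite{Sch} to its analytic site. Let $I\subset\mathbb A_{\inf}$ be the kernel of $\theta$; it is an invertible ideal.

\begin{construction}
For $F\in D^b_{zc}(X,\Z_p)$ and integers $a<b$, put
\[
F\hot\mathbb B^{[a,b)}=\Big(R\lim_m\ F/p^m\otimes^L_{\Z/p^m}(I^a/I^b)/p^m\Big)[1/p].
\]
For $b=a+1$ we denote this by $F(a)\hot\hO$. Let $G_K$ act on $\Z_p[\lambda]$ by $g\lambda=\lambda+\log\chi(g)$, so $\lambda$ plays the role of $\log t$. Let $U_n$ be the polynomials of degree $\le n$, viewed as a local system. Define $\dR(F)$ to be the complete filtered complex on $X$ with
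\[
\Fil^a\dR(F)/\Fil^b\dR(F)=\colim_n R\nu_*\big((F\otimes U_n)\hot\mathbb B^{[a,b)}\big).
\]
The substitution $\lambda\mapsto\lambda+1$ induces an automorphism $\sigma$ of $\dR(F)$.
\end{construction}

The functor $\dR$ on $D^b_{zc}(X)$ is exact, lax symmetric monoidal, and local on $X$. It has pullback maps along morphisms of rigid spaces, and $\sigma$ respects all these structures. Choosing torsion-free lattices shows that $\dR$ carries $D^{\ge0}$ into $D^{\ge0}$. As $\sigma-1$ is surjective on $\Q_p[\lambda]$ with kernel $\Q_p$, we have a triangle
\begin{equation}\label{sigma}
R\nu_*(F(k)\hot\hO)\to\gr^k\dR(F)\xrightarrow{\sigma-1}\gr^k\dR(F).
\end{equation}
Moreover, every cohomology class of $\gr^k\dR(F)$ on $X$ is killed by a power of $\sigma-1$.

If $X$ is smooth, the Poincar\'e lemma \cite[Corollary 6.13]{Sch} gives maps of filtered algebras
\[
\nu^{-1}\Omega^\bullet_X\to\OB^+_{\dR}\otimes\Omega^\bullet_X\xleftarrow{\ \sim\ }\mathbb B^+_{\dR},
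\]
functorially in $X$. Thus $\dR(F)$ is a filtered module over the de Rham complex with its Hodge filtration, and $\sigma$ is linear. In particular, each $\gr^k\dR(F)$ is a complex of $\cO_X$-modules.

\begin{proposition}\label{push}
If $f:Y\to X$ is proper on the support of $F\in D^b_{zc}(Y)$, then the natural map $\dR(Rf_*F)\to Rf_*\dR(F)$ is an isomorphism.
\end{proposition}
\begin{proof}
Writing $F$ as a pushforward from its support, we reduce to proper $f$. The primitive comparison theorem says that, after base change to $C$, the map
\[
Rf_*(F/p)\otimes\cO^+_X/p\to Rf_*(F/p\otimes\cO_Y^+/p)
\]
is an almost isomorphism; see \cite[Theorem 1.1.1 and \S7]{Zav}. This passes from the \'etale to the pro-\'etale site by \cite[Corollary 3.17]{Sch}. Locally, $(I^a/I^b)/p^m$ is a finite extension of copies of $\cO^+/p$, so the same holds with these coefficients. Almost zero complexes are stable under $R\lim$. Finally, $Rf_*$ commutes with $R\lim$ and with uniformly bounded below filtered colimits.
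\end{proof}

\subsection{Devissage}

\begin{definition}
A \emph{log triple} $(Y,D,L)$ consists of a smooth rigid space $Y$, a strict normal crossings divisor $D$, and a local system $L$ on $Y-D$ with unipotent geometric monodromy along $D$. We write $j:Y-D\to Y$ for the inclusion.
\end{definition}

The next lemma is a variant of \cite[Proposition 3.6]{BH}.

\begin{lemma}\label{devissage}
Let $F$ be a sheaf on $X$ with support of dimension $\le e$. Then $F$ is a finite extension of direct summands of sheaves $g_*j_!L$ of the following kind:
\begin{enumerate}
\item $g:Z\to X$ is finite, $\dim Z\le e$, and $j:V\to Z$ is a smooth dense Zariski-open subset;
\item $L=(gj)^*F$ is a nowhere zero local system, with a lattice that is constant modulo $p^2$.
\end{enumerate}
Each $g_*j_!L$ has the form $Rf_*j_!L$ for a log triple $(Y,D,L)$ with $Y-D=V$ and a proper map $f:Y\to X$, which is projective if $X$ is affinoid.
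\end{lemma}
\begin{proof}
Choose a smooth dense Zariski-open $V_0$ in the support on which $F$ is lisse and nowhere zero. Choose a finite \'etale cover $V\to V_0$ trivializing a lattice modulo $p^2$. By \cite[Theorem 1.6]{Han}, it extends to a finite cover $Z$ of the normalized support. The trace makes the extension by zero of $F|_{V_0}$ a summand of $g_*j_!L$, and we conclude by induction on $e$.

Resolution of singularities \cite{Tem} gives $(Y,D)\to Z$. At a classical point $y\in D$, geometric inertia acts through matrices congruent to $1$ modulo $p^2$. The logarithm $N$ of such a matrix is conjugate to $\chi(h)N$ for all $h\in G_{K(y)}$. Hence $N$ is nilpotent.
\end{proof}

We call the objects $Rf_*j_!L$ \emph{generators}. They generate $D^b_{zc}(X)$ as a thick subcategory, and those with $L$ almost de Rham generate every almost de Rham complex. By duality, the objects $Rf_*Rj_*L$ also generate $D^b_{zc}(X)$.

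\subsection{Normal crossings}
Fix a log triple $(Y,D,L)$ with $\dim Y=d$. Let $\epsilon:Y_{\ket}\to Y_{\et}$ be the projection from the Kummer \'etale site. Let $\mu$ be the projection from the pro-Kummer \'etale site to $Y$, and $\mu_C$ its analogue over $Y_C$.

\begin{theorem}[Diao--Lan--Liu--Zhu]\label{DLLZ}
\begin{enumerate}
\item $L$ extends to a local system on $Y_{\ket}$. Modulo $p^m$ one has $R\epsilon_*L=Rj_*L$ and $R\epsilon_*j_!L=j_!L$, and $R\epsilon_*$ commutes with tensoring with $\cO^+/p$.
\item There is a filtered algebra $\OB_{\dR,\log}$ with a log connection, whose de Rham complex is a filtered resolution of $\mathbb B_{\dR}$. Its graded pieces are $\OC(k)$, where $\OC=\gr^0$.
\item $H(L)=\mu_{C*}(L\otimes\OC)$ is a $G_K$-equivariant vector bundle on $Y_C$, and $H$ is a tensor functor on local systems with unipotent monodromy. The sheaf $\mathcal{RH}_{\log}(L)=\mu_{C*}(L\otimes\OB_{\dR,\log})$ has graded pieces $H(L)(k)$, and its connection has nilpotent residues.
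\end{enumerate}
\end{theorem}
\begin{proof}
For (1), see \cite[\S\S4.5, 4.6, 6.3]{DLLZf}. For (2), see \cite[\S\S2.3, 2.4]{DLLZ}. Part (3) is \cite[Theorems 3.2.3, 3.2.4, 3.2.12]{DLLZ}.
\end{proof}

By (1), we may compute $\dR(Rj_*L)$ and $\dR(j_!L)$ on the pro-Kummer \'etale site. The compactly supported half of the next lemma is a form of a computation in \cite{LLZ}.

\begin{lemma}\label{geometric}
The natural map $\alpha:H(L)\otimes\OC\to L\otimes\OC$ is an isomorphism, and
\[
R\mu_{C*}(L\otimes\OC)=H(L),\qquad R\mu_{C*}\big((j_!L\hot\hO)\otimes_{\hO}\OC\big)=H(L)(-D).
\]
\end{lemma}
\begin{proof}
The map $\alpha$ is a morphism of tensor functors on a rigid category, so it is invertible. We may therefore assume $L=\Z_p$. Work locally on $\Spa A$, with a toric chart $T_1,\dots,T_d$ such that $D=\{T_1\cdots T_d=0\}$; some $T_i$ may be units. Extracting all roots of the $T_i$ over $C$ gives a log affinoid perfectoid cover with group $\Gamma=\widehat\Z(1)^d$ and ring
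\[
A_\infty=\widehat{\bigoplus}_{a\in(\Q\cap[0,1))^d}A_C\,T^a.
\]
On this cover $\OC=\hO[W_1,\dots,W_d]$, and the $i$th generator $\gamma_i$ of $\Gamma$ translates $W_i$ by $-1$ \cite[\S2.3]{DLLZ}.

Resolve $j_!\Z_p$ by the constant sheaves on the closed strata $\{T_i=0,\ i\in J\}$. The sheaf $\cO^+/p$ restricts to the corresponding sheaf on each stratum. The preimage of the stratum in our cover is affinoid perfectoid, with ring the quotient of $A_\infty$ by the closed ideal generated by the roots of the $T_i$, $i\in J$. By almost acyclicity, $j_!\Z_p\hot\hO$ has no higher cohomology on the cover, and its sections are
\[
\widehat{\bigoplus}_a\Big(\prod_{a_i=0}T_i\Big)A_C\,T^a.
\]

It remains to take $\Gamma$-cohomology after adjoining the $W_i$. If $a_i\neq0$, then $\gamma_i$ acts on the $a$th summand by a root of unity $\zeta\ne1$ times a unipotent operator. Since $|\zeta-1|\ge|p|^{1/(p-1)}$, the inverse of $\gamma_i-1$ on polynomials of a given degree is bounded uniformly in $a$. So only $a=0$ contributes. As $R\Gamma(\Gamma,C[W_1,\dots,W_d])=C$, we get $A_C$ and $T_1\cdots T_dA_C$ in the two cases.
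\end{proof}

The same computation works after multiplying by a profinite set. Hence $R\mu_*$ of these sheaves is the continuous $G_K$-cohomology of $H(L)$ and $H(L)(-D)$.

We compute it by Sen theory in families; see \cite{Sen}, \cite{Shi} and \cite[\S3]{Pet}. Over an affinoid $\Spa A\subset Y$ and for $m\gg0$, the bundle $H(L)$ descends to a finite projective $A\otimes_KK(\mu_{p^m})$-module $H_m$ with an action of $\mathrm{Gal}(K(\mu_{p^\infty})/K)$. This descent preserves the Galois cohomology of every twist $H(L)(k)\otimes U_n$. An open subgroup acts by $\exp(\log\chi\cdot\Theta)$, where $\Theta$ is the Sen operator. By Shimizu's theorem \cite{Shi}, the characteristic polynomial of $\Theta$ is locally constant on $Y-D$, and hence on $Y$. Its roots are the Sen weights of $L$ at classical points.

The operator $\Theta+k+\partial_\lambda$ is surjective on $H_m[\lambda]$. Setting $\lambda=0$ identifies its kernel with the generalized $(-k)$-eigenspace of $\Theta$, which is a direct summand. By finite Galois descent,
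\begin{equation}\label{Ek}
E^k(L):=\colim_n R\mu_*(L\otimes U_n\otimes\OC(k))
\end{equation}
is a vector bundle in degree $0$. Moreover, the natural map
\begin{equation}\label{senmap}
\bigoplus_k E^k(L)_C(-k)[\lambda]\to H(L)[\lambda]
\end{equation}
is an isomorphism onto the summand on which $\Theta$ has integer eigenvalues.

\begin{proposition}\label{snc}
There is a vector bundle $E(L)$ on $Y$ with a finite filtration, $\gr^kE(L)=E^k(L)$, and an integrable log connection satisfying Griffiths transversality, such that the following hold.
\begin{enumerate}
\item $\dR(Rj_*L)=E(L)\otimes\Omega^\bullet_Y(\log D)$ as filtered $\Omega_Y^\bullet$-modules, and $\gr\dR(j_!L)$ is the subcomplex $\gr\big(E(L)(-D)\otimes\Omega^\bullet_Y(\log D)\big)$ of its associated graded. These identifications respect products and pullbacks.
\item The residues are nilpotent. The functor $E$ commutes with duals and with pullback of log triples. The map $E(L)\otimes E(L')\to E(L\otimes L')$ is a filtered isomorphism if $L$ is almost de Rham.
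\item The rank of $E(L)$ is the number of integer Sen weights of $L$. If $D=\emptyset$, then $E(L)^{\sigma=1}=D_{\dR}(L)$.
\item If $L$ is almost de Rham, so is $Rj_*L$. If moreover $Y$ is proper, so is each $H^i(Y_C,j_!L)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Define $\Fil^aE(L)=\lim_b\colim_n\mu_*(L\otimes U_n\otimes\Fil^a\OB_{\dR,\log}/\Fil^b)$. By \eqref{Ek}, there are no higher direct images, and the graded pieces are the $E^k(L)$. Only finitely many of these are nonzero. This gives (3). The Poincar\'e lemma gives the first assertion of (1). For the second, tensor the graded Poincar\'e resolution, which is flat over $\hO$, with $j_!L\hot\hO$, and apply Lemma~\ref{geometric}.

For (2), note that $E(L)$ maps horizontally to the filtered completion of $\mathcal{RH}_{\log}(L)[\lambda]$. By \eqref{senmap}, this map is injective on graded pieces, even after restriction to a component of $D$. So the residues are nilpotent. The functor $H$ commutes with pullback because $\alpha$ is an isomorphism. The remaining claims in (2) can be read off from the eigenspaces in \eqref{senmap}.

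Now let $L$ be almost de Rham, so \eqref{senmap} is an isomorphism. Filter each $E^k(L)$ by the kernels of the powers of $\sigma-1$, and take $\sigma$-invariants in \eqref{senmap}. We obtain a finite equivariant filtration of $H(L)$ with graded pieces $N_C(k)$, where $N$ is coherent on $Y$ and $k\in\Z$. If $Y$ is proper, primitive comparison and Lemma~\ref{geometric} give
\[
R\Gamma(Y_C,j_!L)\otimes C=R\Gamma\big(Y_C,H(L)(-D)\otimes\Omega^\bullet_Y(\log D)(-\bullet)\big).
\]
Its cohomology groups are thus built from subquotients of sums of $C(k)$'s, and have integer Sen weights.

Finally, let $y\in D$ be a classical point. The logarithmic Galois group at $y$ is $\widehat\Z(1)^r\rtimes G_{K(y)}$, and $(R^ij_*L)_y=H^i(\widehat\Z(1)^r,L_y)$ is a subquotient of a sum of copies of $L_y(-i)$. Specializing $\alpha$ embeds $L_y\otimes C$ equivariantly into $H(L)_y\otimes C[W_1,\dots,W_d]$. The degree filtration on the polynomial ring has graded pieces that are sums of $C(-n)$'s. So $L_y$ has integer Sen weights.
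\end{proof}

For $Y=\Spa K$, the space $E(V)=\dR(V)$ is Fontaine's $D_{\mathrm{pdR}}(V)=(V\otimes B_{\dR}[\log t])^{G_K}$.

\subsection{First consequences}

\begin{corollary}\label{finite}
If $X$ is smooth and $F\in D^b_{zc}(X)$, then $\gr^k\dR(F)$ is a perfect complex of $\cO_X$-modules, and it vanishes for almost all $k$. In particular, $\Fil^k\dR(F)=0$ for $k\gg0$.
\end{corollary}
\begin{proof}
For generators, this follows from Propositions~\ref{push} and \ref{snc} and Kiehl's finiteness theorem. The last claim holds because the filtration is complete.
\end{proof}

\begin{corollary}\label{almost}
On arbitrary rigid spaces, almost de Rham complexes are preserved by the operations in Theorem~\ref{B}~(2) and by perverse truncation. Subquotients of almost de Rham perverse sheaves are almost de Rham.
\end{corollary}
\begin{proof}
Stability under cones, summands, standard truncations, $f^*$, $\otimes$ and $j_!j^*$ is clear on stalks. For proper $Rf_*$, proper base change reduces us to the case where the target is a point. There we apply Proposition~\ref{snc}~(4) to generators. The dual of a generator is a twist and shift of $Rf_*Rj_*L^\vee$, so the same proposition gives stability under $\bD$. The other operations are composites of these.

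Perverse truncations are built from these operations and standard truncations by gluing \cite[1.4.10]{BBD}. So almost de Rham perverse sheaves are closed under kernels, cokernels and extensions, and they include intermediate extensions of almost de Rham local systems. By induction on the support, the simple constituents of any one of them are such intermediate extensions. This gives the last claim.
\end{proof}

\section{The Riemann--Hilbert functor}

In this section, we prove Theorem~\ref{A}. Throughout, $X$ is smooth of dimension $d$.

\subsection{Filtered $\sD$-modules}
Filter $\sD_X$ by order, with vector fields in $\Fil^{-1}$, and put $S=\gr\sD_X=\Sym T_X$. Call a filtered complex \emph{bounded} if $\Fil^k\simeq0$ for $k\gg0$. For a right $\sD_X$-module $M$, let $\Sp(M)=M\otimes\wedge^{-\bullet}T_X$ be its Spencer complex, an $\Omega^\bullet_X$-module.

Conversely, a bounded filtered $\Omega_X^\bullet$-module has a model $\mathcal C$ with $\Fil^k\mathcal C=0$ for $k\gg0$. Then $\mathcal C\otimes_{\cO_X}\sD_X$ is a filtered complex of right $\sD_X$-modules, with differential given in coordinates by
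\[
c\otimes Q\mapsto dc\otimes Q+\textstyle\sum_i dx_i\cdot c\otimes\partial_iQ .
\]
On the associated graded, the second term raises the grading of $\gr\mathcal C$. Hence
\begin{equation}\label{grfil}
\gr(\mathcal C\otimes\sD_X)\text{ has a filtration with graded pieces }\gr^k\mathcal C\otimes_{\cO_X}S,
\end{equation}
which is finite in each degree of the grading.

\begin{lemma}\label{koszul}
\begin{enumerate}
\item The functors $\Sp$ and $-\otimes\sD_X$ are inverse equivalences between the derived categories of bounded filtered $\sD_X$-modules and of bounded filtered $\Omega^\bullet_X$-modules.
\item They identify $f_+$ with $Rf_*$.
\item If $\gr\mathcal C$ is perfect over $\cO_X$, then $\mathcal C\otimes\sD_X$ is coherent. Its dual $\mathbb D(\mathcal C\otimes\sD_X)$ corresponds to $\inthom_{\Omega^\bullet_X}(\mathcal C,\Omega_X^\bullet(d)[2d])$, whose $k$th graded piece is $\inthom_{\cO_X}(\gr^{-k}\mathcal C,\omega_X[d])$.
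\end{enumerate}
\end{lemma}
\begin{proof}
This is Saito's formalism of induced $\sD$-modules \cite[\S\S2.2--2.4]{Saito}, in the language of \cite{Kap}; the arguments are unchanged on a rigid space. By \eqref{grfil}, $-\otimes\sD_X$ preserves filtered quasi-isomorphisms. The two functors are adjoint, and on associated graded objects the unit and counit reduce to the Koszul resolution of $\cO_X$ over $S$. This gives (1). Part (2) is the projection formula for the locally free module $\sD_X$. Coherence in (3) follows from \eqref{grfil}. The rest comes from $\mathscr H\mathrm{om}_{\Omega^\bullet_X}(\mathcal C,\Omega^\bullet_X)=\mathscr H\mathrm{om}_{\cO_X}(\mathcal C,\omega_X[-d])$, together with the fact that the dual of an induced module is induced from the Serre dual.
\end{proof}

\begin{definition}
For $F\in D^b_{zc}(X)$, put $\RH(F)=\dR(F)\otimes_{\cO_X}\sD_X$. We write $M(F)$ for the underlying complex of unfiltered $\sD_X$-modules.
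\end{definition}

Corollary~\ref{finite}, Proposition~\ref{push} and Lemma~\ref{koszul} give the following.

\begin{proposition}\label{RHpush}
$\RH(F)$ is coherent, and $\Sp\RH(F)=\dR(F)$. If $f$ is a map of smooth spaces that is proper on the support of $F$, then $\RH(Rf_*F)\simeq f_+\RH(F)$, compatibly with $\sigma$.\qed
\end{proposition}

\subsection{Duality}
We have $\omega_X^{\et}=\Q_p(d)[2d]$, so $\dR(\omega_X^{\et})=\Omega^\bullet_X(d)[2d]$ with trivial action of $\sigma$. Its $\gr^0$ is $\omega_X[d]$. For a proper map $f:Y\to X$ with $Y$ smooth of dimension $e$, the \'etale trace therefore induces a map
\[
t_f:Rf_*\omega_Y[e]\to\omega_X[d].
\]

\begin{lemma}\label{trace}
If $X$ is affinoid and $f$ is projective, then $t_f$ is the Grothendieck trace, up to multiplication by a unit on $Y$.
\end{lemma}
\begin{proof}
Coherent duality applies by relative GAGA. It shows that $t_f$ is the Grothendieck trace precomposed with some $u_f\in\cO(Y)$. These functions are multiplicative under composition, so it suffices to treat closed immersions and projections $\mathbf P^N_X\to X$.

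For closed immersions the question is local, and we may assume $Y$ is a smooth divisor. The cone of the \'etale trace is then $Rj_*\Q_p(d)[2d]$. By Proposition~\ref{snc}, $t_f$ is the class of an extension
\[
0\to\omega_X\to\omega_X(Y)\to\omega_Y\to0.
\]
If $u_f$ vanished at a point, the middle term would need two generators there. So $u_f$ is a unit.

For a projection, $u_f$ is pulled back from $X$. If $s$ is a section, then $u_fu_s=1$.
\end{proof}

\begin{theorem}[Duality]\label{duality}
Evaluation induces an isomorphism $\RH(\bD F)\simeq\mathbb D\RH(F)$, under which $\sigma$ corresponds to $\mathbb D(\sigma)^{-1}$. In particular,
\begin{equation}\label{grdual}
\gr^k\dR(\bD F)\simeq\inthom_{\cO_X}(\gr^{-k}\dR(F),\omega_X[d]).
\end{equation}
\end{theorem}
\begin{proof}
Evaluation gives a $\sigma$-invariant pairing $\dR(F)\otimes_{\Omega_X^\bullet}\dR(\bD F)\to\Omega^\bullet_X(d)[2d]$. By Lemma~\ref{koszul}~(3), it is enough to prove that the induced map \eqref{grdual} is an isomorphism. We may assume that $X$ is affinoid and $F=Rf_*j_!L$ is a generator. Then $\bD F=Rf_*Rj_*L^\vee(e)[2e]$, where $e=\dim Y$. The pairing for $F$ is the pushforward of the pairing for $j_!L$, followed by $t_f$. By Lemma~\ref{trace} and coherent duality, we may assume $f$ is the identity.

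By Proposition~\ref{snc}, the pairing is now the wedge product
\[
\gr^{-k}\big(E(L)(-D)\otimes\Omega^\bullet(\log D)\big)\otimes\gr^{d+k}\big(E(L)^\vee\otimes\Omega^\bullet(\log D)\big)\to\Omega^d(\log D)(-D)[-d],
\]
followed by $\gr^d\dR(j_!\Q_p)\to\gr^d\dR(\Q_p)$. The wedge product is perfect term by term. The last map is the identity of $\omega_X[-d]$, since it commutes with the inclusions of both sides into $\gr^d\dR(Rj_*\Q_p)=\omega_X(D)[-d]$.
\end{proof}

\subsection{Perverse sheaves}
We need a bound on amplitude and a bound on support. The first uses perfectoidization as in \cite{ICM,Zav}.

\begin{lemma}\label{amplitude}
If $F$ is a sheaf with support of dimension $\le e$, then $\gr\dR(F)\in D^{\le e}$.
\end{lemma}
\begin{proof}
Let $K_\infty$ be the completion of $K(\mu_{p^\infty})$. We first claim that, for any affinoid $Z$, the complex $R\Gamma(Z_{K_\infty},\cO^+/p)$ is almost concentrated in degrees $\le n=\dim Z$. Choose a finite map from $Z$ to the $n$-dimensional polydisc, viewed as the rational subset $\{|T_i-1|\le|p|\}$ of a torus. Extracting $p$-power roots of the $T_i$ gives an affinoid perfectoid $\Z_p^n$-torsor over this polydisc. Its pullback to $Z_{K_\infty}$ is represented by an affinoid perfectoid space, by \cite[Theorem 10.11]{BS}. There $\cO^+/p$ is almost acyclic, and the claim follows because $\Z_p^n$ has cohomological dimension $n$.

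We may assume $X$ is affinoid and $F=g_*j_!L$ as in Lemma~\ref{devissage}. Modulo $p$, the sheaf $j_!L(k)$ on $Z_{K_\infty}$ is a sum of copies of $j_!\mathbf F_p$. The claim for $Z$ and for $Z-V$, which has dimension $<e$, shows that $R\Gamma(Z_{K_\infty},j_!\mathbf F_p\otimes\cO^+/p)$ is almost in $D^{\le e}$. The same then holds modulo $p^m$, with almost surjective transition maps in degree $e$. Passing to the limit and descending along $K_\infty/K$ gives
\[
R\Gamma(X,F(k)\hot\hO)=R\Gamma(Z,j_!L(k)\hot\hO)\in D^{\le e+1}.
\]

Let $N$ be the highest nonzero cohomology module of $R\Gamma(X,\gr^k\dR(F))$, in degree $i$. It is finitely generated over $\cO(X)$, so $\sigma-1$ is nilpotent on it and has nonzero cokernel. By \eqref{sigma}, this cokernel is $H^{i+1}(X,F(k)\hot\hO)$. Hence $i\le e$.
\end{proof}

\begin{lemma}\label{isotropic}
For any $F\in D^b_{zc}(X)$, the support of $\gr\RH(F)$ in $T^*X$ is contained in an isotropic subset. In particular, it has dimension $\le d$.
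\end{lemma}
\begin{proof}
We may assume $X=\Spa A$ and $F=Rf_*Rj_*L$ with $f$ projective, and work with schemes of finite type over $A$. By Proposition~\ref{snc},
\begin{equation}\label{explicit}
\RH(F)=Rf_*\big(E(L)\otimes\Omega^\bullet_Y(\log D)\otimes_{\cO_Y}f^*\sD_X\big).
\end{equation}
Pass to associated graded objects and filter by the grading of $\gr E(L)$. The complex being pushed forward is then built from Koszul complexes on $Y\times_XT^*X$ for the section $(y,\xi)\mapsto f^*\xi$ of $\Omega^1_Y(\log D)$. So it is supported on the zero locus $\Sigma$ of this section.

At a point $(y,\xi)\in\Sigma$, the covector $f^*\xi$ kills the tangent space of the stratum of $(Y,D)$ through $y$. Thus the tautological $1$-form of $T^*X$ pulls back to zero on every smooth subscheme of $\Sigma$ lying over a single stratum. Each irreducible closed subset $\Lambda$ of the image of $\Sigma$ is dominated by such a subscheme. By generic smoothness, the tautological form vanishes generically on $\Lambda$, and hence so does the symplectic form.
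\end{proof}

\begin{theorem}[Perverse sheaves]\label{perverse}
Let $P$ be a perverse sheaf on $X$.
\begin{enumerate}
\item $\RH(P)$ is a holonomic $\sD_X$-module with a good filtration, placed in degree $0$. If it is nonzero, $\gr\RH(P)$ is Cohen--Macaulay with Lagrangian support.
\item $\RH$ is exact on perverse sheaves, and sends every morphism between them to a strict morphism.
\item For every $F\in D^b_{zc}(X)$, the complex $\RH(F)$ is strict, with cohomology $\RH({}^{\mathfrak p}\mathcal H^iF)$. In particular, $f_+\RH(P)$ is strict for every proper $f$.
\item $\RH$ is faithful on almost de Rham perverse sheaves.
\end{enumerate}
\end{theorem}
\begin{proof}
Put $N=\gr\RH(P)$ and $N^\vee=\inthom_S(N,S)[d]$. These are perfect complexes over the regular ring $S$. Since $\dim\operatorname{supp}\mathcal H^i(P)\le-i$, Lemma~\ref{amplitude} gives $\gr\dR(P)\in D^{\le0}$. By \eqref{grfil}, $N\in D^{\le0}$. By \eqref{grfil} and \eqref{grdual}, $N^\vee$ is a finite extension of the complexes $\gr^k\dR(\bD P)\otimes\omega_X^{-1}\otimes S$. As $\bD P$ is perverse, $N^\vee\in D^{\le0}$ too.

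Both complexes have support of codimension $\ge d$ by Lemma~\ref{isotropic}. A finite $S$-module $Q$ with such a support has $\Ext^i_S(Q,S)=0$ for $i<d$. So $(-)^\vee$ takes complexes in $D^{\le0}$ with such a support into $D^{\ge0}$. Applying this to $N$ and $N^\vee$, we find that both lie in degree $0$. Hence $N$ is zero or Cohen--Macaulay of pure dimension $d$.

Each $\Fil^k\RH(P)$ is a finite extension of graded pieces. It therefore lies in degree $0$, and the transition maps are injective. This proves (1).

By (1), $\RH$ is $t$-exact from the perverse $t$-structure to the standard one on complexes of Rees modules, and perverse sheaves go to Rees modules of filtered modules. This gives (3). It also shows that each $\Fil^k\RH$ is exact on perverse sheaves, which gives (2).

For (4), it is enough to show that $\RH(P)\ne0$ if $P\ne0$ is almost de Rham. On a suitable affinoid open, $P$ is the pushforward of a nonzero shifted local system $L$ on a smooth closed subspace. Then $E(L)\ne0$. If $k$ is minimal with $E^k(L)\ne0$, then $\gr^k\dR(P)$ is a shift of $E^k(L)$.
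\end{proof}

\begin{remark}
The functor $\RH$ sees only integer Sen weights, but the other weights can be reached by twisting. In the last paragraph, let $P\neq0$ be arbitrary, and let $V$ be the $G_K$-representation induced from the dual of a classical stalk of $L$. Then $\RH(P\otimes V)\ne0$.
\end{remark}

\subsection{Pullbacks, $\otimes$, and $\inthom$}
We use the usual operations on $\sD$-modules \cite{HTT}, and write $R\Gamma_{[Z]}$ for algebraic local cohomology. We will also use the following consequence of the Nullstellensatz: in a module with a good filtration, a section supported on a Zariski-closed set $Z$ is locally killed by a power of the ideal of $Z$.

\begin{proposition}[Local cohomology]\label{local}
Let $i:Z\to X$ be a Zariski-closed immersion with complement $j$. Then $M(i_*i^!F)\simeq R\Gamma_{[Z]}M(F)$. If $Z=\{h=0\}$, then $h$ acts invertibly on the cohomology of $M(Rj_*j^*F)$.
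\end{proposition}
\begin{proof}
We may work locally, and begin with the second claim. Apply Lemma~\ref{devissage} to the cohomology sheaves of $j_!j^*\bD F$ and dualize. This reduces us to a complex of the form \eqref{explicit} in which $h$ is invertible on $Y-D$.

In \eqref{explicit}, we may replace $E(L)$ by $E(L)(*D)$. Indeed, allow poles along one component $\{T=0\}$ at a time. On the quotient with pole order exactly $n>0$, contraction with $T\partial_T$ is a homotopy from $\mathrm{Res}-n$ to zero. Here $\mathrm{Res}$ is the residue of $E(L)$, as $f^*\sD_X$ has no pole. It is nilpotent, so the quotient is acyclic. Now $h$ is invertible on $E(L)(*D)$. Using the order filtration, we see that right multiplication by $h$ is bijective on $E(L)(*D)\otimes f^*\sD_X$. This proves the second claim.

By Mayer--Vietoris, $R\Gamma_{[Z]}M(Rj_*j^*F)=0$ for every $Z$. On the other hand, the cohomology of $M(i_*i^!F)$ is supported on $Z$, so $R\Gamma_{[Z]}$ fixes it. The first claim follows from the localization triangle.
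\end{proof}

\begin{proposition}[External products]\label{external}
Let $F$ and $F'$ be complexes on smooth spaces, with $F$ almost de Rham. Then the cup product $\RH(F)\boxtimes\RH(F')\to\RH(F\boxtimes F')$ is a filtered isomorphism, carrying $\sigma\boxtimes\sigma$ to $\sigma$.
\end{proposition}
\begin{proof}
By \eqref{grfil}, it suffices to prove that $\gr\dR(F)\boxtimes\gr\dR(F')\to\gr\dR(F\boxtimes F')$ is an isomorphism of perfect complexes. We may assume that the spaces are affinoid, and that $F=Rf_*j_!L$ and $F'=Rf'_*j_!L'$ are generators with $L$ almost de Rham. Proper base change gives $F\boxtimes F'=R(f\times f')_*j_!(L\boxtimes L')$. The claim now follows from Proposition~\ref{snc}~(1), (2) and the K\"unneth formula for coherent sheaves.
\end{proof}

\begin{theorem}\label{operations}
The functor $M$ commutes with $f^*$ and $f^!$ for every map $f$ of smooth spaces. On almost de Rham complexes, it commutes with $\otimes$ and $\inthom$. In each case, the automorphism $\sigma$ of the result is obtained by applying the operation to $\sigma$ in covariant variables and to $\sigma^{-1}$ in contravariant ones.
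\end{theorem}
\begin{proof}
Let $i$ be a closed immersion of smooth spaces. By Propositions~\ref{RHpush} and \ref{local},
\[
i_+M(i^!F)\simeq R\Gamma_{[Z]}M(F)\simeq i_+i^!M(F).
\]
Since $i^!i_+$ is the identity, $M$ commutes with $i^!$. By Theorem~\ref{duality}, it commutes with $i^*$. In general, we have
\[
f^*F=\Gamma_f^*(\Q_p\boxtimes F),\quad f^!=\bD f^*\bD,\quad F\otimes G=\Delta^*(F\boxtimes G),\quad\inthom(F,G)=\bD(F\otimes\bD G),
\]
where $\Gamma_f$ is the graph and $\Delta$ the diagonal. The same formulas give the operations on holonomic complexes. We conclude by Proposition~\ref{external} and Theorem~\ref{duality}.
\end{proof}

\begin{corollary}\label{ext}
If $F,G$ are almost de Rham, then
\[
R\Hom_{\sD_X}(M(F),M(G))\simeq R\Gamma\big(X,\dR(\inthom(F,G))\big).
\]
If $X$ is proper, the $i$th cohomology group is $D_{\mathrm{pdR}}(\Ext^i(F_C,G_C))$, and has the same dimension as $\Ext^i(F_C,G_C)$.
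\end{corollary}
\begin{proof}
For coherent complexes $N,N'$, one has $\inthom_{\sD_X}(N,N')=\Sp\Delta^!(\mathbb DN\boxtimes N')$. By Theorem~\ref{operations}, $\Delta^!(\mathbb DM(F)\boxtimes M(G))=M(\inthom(F,G))$. This gives the formula. The rest follows from Proposition~\ref{push} and Corollary~\ref{almost}.
\end{proof}

\section{De Rham sheaves}\label{sec:dR}

In this section, we study the objects of Definition~\ref{introdef}, and prove Theorem~\ref{B} and Corollary~\ref{C}. We call a local system de Rham if its classical stalks are; this is the usual notion by \cite{LZ}.

\subsection{Smooth spaces}

\begin{lemma}\label{lisse}
A local system $L$ on a smooth space is de Rham if and only if it is almost de Rham and $\sigma=1$ on $E(L)$.
\end{lemma}
\begin{proof}
On a point, this follows from $\dim D_{\dR}(L)=\dim E(L)^{\sigma=1}\le\dim E(L)\le\dim L$. The general case follows because $E(L)$ is a vector bundle whose formation commutes with restriction to classical points.
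\end{proof}

\begin{theorem}\label{smoothdR}
Theorem~\ref{B}~(1)--(3) hold for smooth spaces. Moreover, $Rf_*F$ is de Rham whenever $F$ is de Rham and $f$ is proper on the support of $F$.
\end{theorem}
\begin{proof}
All the operations preserve almost de Rham complexes by Corollary~\ref{almost}. By Propositions~\ref{RHpush} and \ref{local} and Theorems~\ref{duality} and \ref{operations}, each corresponds to a functor on $\sD$-modules, and $\sigma$ on the result is the image of $\sigma^{\pm1}$ under this functor. This proves (2) and the last assertion. The perverse half of (3) follows from Theorem~\ref{perverse}~(3). Applying (2) to the inclusion of a classical point shows that the cohomology sheaves of a de Rham complex have de Rham stalks. It remains to prove that a sheaf $F$ with de Rham stalks is de Rham.

We argue by induction on the dimension of the support. There is an exact sequence
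\[
0\to A\to F\xrightarrow{\pi}B\to0,
\]
where $A$ is the extension by zero of a de Rham local system $L$ from a smooth dense Zariski-open subset $V$ of the support, and $B$ is the restriction of $F$ to the complement. By induction, $B$ is de Rham.

We next show that $A$ is de Rham. Write $A=Rf_*j_!L$, where $f:Y\to X$ is proper, $Y$ is smooth, and $j:V\to Y$ is the complement of a divisor $D$. By Proposition~\ref{local}, the cohomology modules of $M(Rj_*L^\vee)$ have no sections supported on $D$. So, on each component of $Y$, this complex lies in a single degree, and its endomorphisms are determined on $V$. By Lemma~\ref{lisse}, $Rj_*L^\vee$ is de Rham. Duality and pushforward give the claim for $A$.

We have $\inthom(A,B)=0$. Also $\inthom(B,A)\in D^{\ge1}$, since the stalks of $A$ vanish on the support of $B$. By Corollary~\ref{ext},
\begin{equation}\label{orth}
\Hom(M(A)[1],M(B))=0\qquad\text{and}\qquad\Hom(M(B),M(A))=0.
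\end{equation}
Since $\sigma=1$ on $M(A)$, the endomorphism $\sigma-1$ of $M(F)$ can be written as $\varphi\pi$ with $\varphi:M(B)\to M(F)$. Since $\sigma=1$ on $M(B)$, we have $\pi\varphi\pi=0$. The first vanishing in \eqref{orth} gives $\pi\varphi=0$. So $\varphi$ factors through $M(A)$, and the second vanishing gives $\varphi=0$.
\end{proof}

\subsection{Singular spaces}

\begin{theorem}\label{embedded}
On an embeddable space, the de Rham condition does not depend on the embedding. Theorem~\ref{B}~(1)--(3) hold for embeddable spaces.
\end{theorem}
\begin{proof}
Let $i:X\to W$ and $i':X'\to W'$ be closed immersions into smooth spaces. Let $f:X'\to X$ be a morphism with graph $\Gamma\subset W'\times W$, and let $q,q'$ be the projections to $W,W'$. Then
\[
i'_*f^*F=Rq'_*(\Q_{p,\Gamma}\otimes q^*i_*F),\qquad i_*Rf_*G=Rq_*(\Q_{p,\Gamma}\otimes q'^*i'_*G).
\]
The sheaf $\Q_{p,\Gamma}$ has de Rham stalks. The map $q'$ is proper on $\Gamma$, and so is $q$ if $f$ is proper. By Theorem~\ref{smoothdR}, pullback and proper pushforward preserve de Rham complexes. Taking $f=\mathrm{id}$ gives independence of the embedding. The remaining assertions follow from Theorem~\ref{smoothdR} applied on $W$.
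\end{proof}

For a perverse sheaf, $\sigma$ is an automorphism of a single module, so the condition $\sigma=1$ is local. It can thus be tested on any one affinoid cover, with any embeddings. A proper rigid space need not be given with an embedding in a smooth one, so direct images require a gluing argument.

\begin{theorem}\label{singular}
Theorem~\ref{B}~(4) holds.
\end{theorem}
\begin{proof}
Stability under subquotients and duality is local, and follows from Corollary~\ref{almost}, exactness of $\RH$, and Theorem~\ref{duality}.

Let $P$ be the intermediate extension of a de Rham local system, with boundary $i:Z\to X$. It is almost de Rham by Corollary~\ref{almost}. Work locally in a smooth embedding. Since $i^!P$ lies in perverse degrees $\ge1$, Proposition~\ref{local} shows that $M(P)$ has no sections supported on $Z$. By Lemma~\ref{lisse}, the image of $\sigma-1$ is supported on $Z$. So it vanishes.

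Now let $f:Y\to X$ be proper, and let $P$ be a de Rham perverse sheaf on $Y$. After localizing and embedding, we may assume $X$ is a smooth affinoid. We show that $\sigma$ is the identity of $Rf_*\dR(P)$ in the derived category of filtered $\Omega^\bullet_X$-modules. By Proposition~\ref{push} and Theorem~\ref{smoothdR}, this suffices.

Cover $Y$ by finitely many affinoids $Y_a$, and embed each in a relative polydisc $W_a$ over $X$. For a nonempty set $J$ of indices, let $Y_J=\bigcap_{a\in J}Y_a$, and let $W_J$ be the fibre product of the $W_a$ over $X$. As $f$ is separated, $Y_J\to W_J$ is a closed immersion. Let $\Omega_J$ be the sheaf-theoretic restriction of $\Omega^\bullet_{W_J}$ to $Y_J$. The restrictions $\dR(P)|_{Y_J}$ form a module $\mathcal C$ over the diagram of ringed spaces $(Y_J,\Omega_J)$, and $\sigma$ is an automorphism of $\mathcal C$. By \v Cech descent,
\[
Rf_*\dR(P)=\lim_J R(f|_{Y_J})_*\big(\dR(P)|_{Y_J}\big)
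\]
as $\Omega^\bullet_X$-modules, and the right side is a functor of $\mathcal C$. So it is enough to show that $\sigma$ is homotopic to the identity of $\mathcal C$.

The space of endomorphisms of $\mathcal C$ is the limit, over inclusions $J\subset J'$, of the spaces of $\Omega_J|_{Y_{J'}}$-linear endomorphisms of $\dR(P)|_{Y_{J'}}$. By Lemma~\ref{koszul} and Theorem~\ref{perverse}, each of these is the endomorphism space of a single filtered $\sD$-module on an open subset of $W_J$. It is therefore discrete. As $P$ is de Rham, $\sigma$ is the identity in each of these sets, and hence in their limit.
\end{proof}

\subsection{Intersection cohomology}
Let $j:X\to\overline X$ be a Zariski-open immersion with $\overline X$ proper. For $P\in D^b_{zc}(\overline X)$, put
\[
H^i(X_C,P)=H^i(\overline X_C,Rj_*j^*P),\qquad H^i_c(X_C,P)=H^i(\overline X_C,j_!j^*P).
\]
For $P=\IC_{\overline X}$, the first group is the intersection cohomology of \cite[Remark 4.14]{BH}. By Theorem~\ref{singular}, the next result contains Corollary~\ref{C}.

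\begin{theorem}[The de Rham comparison]\label{IH}
Let $P$ be a de Rham perverse sheaf on $\overline X$.
\begin{enumerate}
\item The representations $H^i(X_C,P)$ and $H^i_c(X_C,P)$ are de Rham.
\item If $\overline X$ is closed in a smooth space $W$, there is a filtered $G_K$-equivariant isomorphism
\[
H^i(\overline X_C,P)\otimes_{\Q_p}B_{\dR}\simeq H^i(W,\Sp\RH(P))\otimes_KB_{\dR},
\]
and the spectral sequence of the filtration on $R\Gamma(W,\Sp\RH(P))$ degenerates at $E_1$.
\end{enumerate}
\end{theorem}
\begin{proof}
For (1), let $\pi:X'\to\overline X$ be the blowup of the boundary, so $j':X\to X'$ is the complement of a Cartier divisor. The complex $P'=Rj'_*j'^*\pi^*P$ is almost de Rham by Corollary~\ref{almost}. Locally, embed $X'$ in a smooth space and lift an equation of the boundary to a function $h$. By Proposition~\ref{local}, the cohomology modules of $M(P')$ have no sections supported on $\{h=0\}$. Away from this set, $M(P')$ lies in degree $0$ and $\sigma=1$. So the same holds everywhere. By Theorem~\ref{perverse}~(3) and (4), $P'$ is a de Rham perverse sheaf. Theorem~\ref{singular} for $X'\to\Spa K$ shows that $H^i(X_C,P)$ is de Rham. The group $H^i_c(X_C,P)$ is dual to $H^{-i}(X_C,\bD P)$, so it is de Rham too.

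For (2), Proposition~\ref{RHpush} gives $R\Gamma(W,\Sp\RH(P))=\dR(R\Gamma(\overline X_C,P))$. By Theorem~\ref{perverse}~(3) on $\Spa K$, this complex is strict, with cohomology $D_{\mathrm{pdR}}(H^i(\overline X_C,P))$. By (1), these are the filtered spaces $D_{\dR}(H^i(\overline X_C,P))$.
\end{proof}

\subsection{Some questions}
Our compatibility with pullback concerns the underlying $\sD$-modules. In Saito's theory, the filtration on a pullback is recovered from the $V$-filtration.

\begin{question}
Is $\RH(P)$ quasi-unipotent and regular along every hypersurface, in the sense of \cite[\S3.2]{Saito}, with the graded pieces of the $V$-filtration computing $\RH$ of the nearby and vanishing cycles?
\end{question}

\begin{question}
Does Definition~\ref{introdef} agree, for perverse sheaves, with the definition in \cite{Wie}? The two agree for local systems.
\end{question}

\begin{thebibliography}{DLLZ23b}

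\bibitem[BBD82]{BBD}
A.~Beilinson, J.~Bernstein, and P.~Deligne.
Faisceaux pervers.
\emph{Ast\'erisque}, 100, 1982.

\bibitem[BH22]{BH}
B.~Bhatt and D.~Hansen.
The six functors for Zariski-constructible sheaves in rigid geometry.
\emph{Compos. Math.}, 158:437--482, 2022.

\bibitem[Bha22]{ICM}
B.~Bhatt.
Algebraic geometry in mixed characteristic.
In \emph{Proc. Int. Cong. Math. 2022}, vol.~2, 712--748.

\bibitem[BS22]{BS}
B.~Bhatt and P.~Scholze.
Prisms and prismatic cohomology.
\emph{Ann. of Math.}, 196:1135--1275, 2022.

\bibitem[DLLZ23a]{DLLZf}
H.~Diao, K.-W.~Lan, R.~Liu, and X.~Zhu.
Logarithmic adic spaces: some foundational results.
In \emph{$p$-adic Hodge theory, singular varieties, and non-abelian aspects}, Simons Symposia. Springer, 2023.

\bibitem[DLLZ23b]{DLLZ}
H.~Diao, K.-W.~Lan, R.~Liu, and X.~Zhu.
Logarithmic Riemann--Hilbert correspondences for rigid varieties.
\emph{J. Amer. Math. Soc.}, 36:483--562, 2023.

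\bibitem[Fon04]{Fon}
J.-M.~Fontaine.
Arithm\'etique des repr\'esentations galoisiennes $p$-adiques.
\emph{Ast\'erisque}, 295:1--115, 2004.

\bibitem[Han20]{Han}
D.~Hansen.
Vanishing and comparison theorems in rigid analytic geometry.
\emph{Compos. Math.}, 156:299--324, 2020.

\bibitem[HTT08]{HTT}
R.~Hotta, K.~Takeuchi, and T.~Tanisaki.
\emph{$D$-modules, perverse sheaves, and representation theory}.
Birkh\"auser, 2008.

\bibitem[Kap91]{Kap}
M.~Kapranov.
On DG-modules over the de Rham complex and the vanishing cycles functor.
In \emph{Algebraic geometry (Chicago, 1989)}, Lecture Notes in Math. 1479. Springer, 1991.

\bibitem[LLZ23]{LLZ}
K.-W.~Lan, R.~Liu, and X.~Zhu.
De Rham comparison and Poincar\'e duality for rigid varieties.
\emph{Peking Math. J.}, 6, 2023.

\bibitem[LRZ24]{LRZ}
S.~Li, E.~Reinecke, and B.~Zavyalov.
Relative Poincar\'e duality in nonarchimedean geometry.
Preprint, 2024.

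\bibitem[LZ17]{LZ}
R.~Liu and X.~Zhu.
Rigidity and a Riemann--Hilbert correspondence for $p$-adic local systems.
\emph{Invent. Math.}, 207:291--343, 2017.

\bibitem[Pet23]{Pet}
A.~Petrov.
Geometrically irreducible $p$-adic local systems are de Rham up to a twist.
\emph{Duke Math. J.}, 172, 2023.

\bibitem[Sai88]{Saito}
M.~Saito.
Modules de Hodge polarisables.
\emph{Publ. Res. Inst. Math. Sci.}, 24:849--995, 1988.

\bibitem[Sch13]{Sch}
P.~Scholze.
$p$-adic Hodge theory for rigid-analytic varieties.
\emph{Forum Math. Pi}, 1:e1, 2013. Corrigendum, 4:e6, 2016.

\bibitem[Sen93]{Sen}
S.~Sen.
An infinite dimensional Hodge--Tate theory.
\emph{Bull. Soc. Math. France}, 121:13--34, 1993.

\bibitem[Shi18]{Shi}
K.~Shimizu.
Constancy of generalized Hodge--Tate weights of a local system.
\emph{Compos. Math.}, 154:2606--2642, 2018.

\bibitem[Tem18]{Tem}
M.~Temkin.
Functorial desingularization over $\mathbf Q$: boundaries and the embedded case.
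\emph{Israel J. Math.}, 224:455--504, 2018.

\bibitem[Wie26]{Wie}
F.~Wiersig.
A fully faithful $p$-adic Riemann--Hilbert functor for filtered coherent $\mathcal D$-modules.
arXiv:2609.24123, 2026.

\bibitem[Yan26]{Yang}
J.~Yang.
Projective decomposition and intersection cohomology of rigid spaces.
arXiv:2610.25321, 2026.

\bibitem[Zav21]{Zav}
B.~Zavyalov.
Almost coherent modules and almost coherent sheaves.
arXiv:2110.10773, 2021.

\end{thebibliography}

\end{document}
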